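\documentclass[10pt]{report}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{\bf The Least Codimension of the Gauss Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Gauss equation writes the curvature of a submanifold of Euclidean space as a quadratic expression in its second fundamental form. Berger, Bryant and Griffiths showed in 1983 that in dimension $n$ it can be solved for every curvature tensor once the codimension reaches $\binom{n-1}{2}+2$. Counting parameters gives a lower bound less than half as large. We close this gap to leading order: the least codimension in which the equation is always solvable is
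$$\left(\frac{3-\sqrt3}{6}+o(1)\right)n^{2}.$$
We first reduce the problem to the linear independence of three subspaces of a fourfold tensor product. We then show that a random choice makes these subspaces asymptotically free, and remove the few remaining relations by an algebraic argument. The same leading term holds for normal spaces of any signature, and for global smooth solutions on an arbitrary Riemannian manifold. We end with a conjecture about the error term.
\end{abstract}

\tableofcontents

\chapter{Introduction}

\section{Motivation - The Berger-Bryant-Griffiths Theorem}

Let $E$ be a real vector space of dimension $n\geqslant2$ and let $S$ be the space of symmetric bilinear forms on $E$. Let $\K$ be the space of algebraic curvature tensors on $E$. These are the $4$-linear forms with the symmetries of the Riemann tensor, including the first Bianchi identity. There is a symmetric bilinear map $\wedge:S\times S\to\K$ determined by
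$$(h\wedge h)(x,y,z,w):=h(x,z)h(y,w)-h(x,w)h(y,z).$$

Suppose that a Riemannian $n$-manifold is isometrically immersed in $\R^{n+r}$. At each point its curvature tensor $R$ and the components $h_1,\ldots,h_r\in S$ of its second fundamental form satisfy the Gauss equation:
\begin{equation}\label{gauss}
R=\sum_{\alpha=1}^{r}h_\alpha\wedge h_\alpha.
\end{equation}
Solving this for the $h_\alpha$ is the first step in constructing an immersion, and its unsolvability is the first obstruction to one. It is therefore natural to ask for the least $r$ at which the obstruction disappears for all $R$. The Janet-Cartan theorem shows that $r=\binom n2$ is enough. A better bound was proved in \cite{BBG}:

\begin{thm}[Berger-Bryant-Griffiths]
If $r\geqslant\binom{n-1}{2}+2$ then equation \eqref{gauss} has a solution for every $R\in\K$.
\end{thm}

The tensors that arise in small codimension were studied by Agaoka \cite{Agaoka}. A version of the question in which the summands of \eqref{gauss} may carry signs grew out of work of Fiedler \cite{Fiedler} and Gilkey \cite{Gilkey}. For that version the least number of summands is placed between $\lfloor n/2\rfloor$ and $\binom{n+1}{2}$ in \cite{DG} and \cite{DFGG}.

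All of these upper bounds have leading term $n^2/2$. The general rank bound of Barvinok \cite{Barvinok} and Pataki \cite{Pataki} for positive semidefinite solutions of linear equations can be used to lower this to $n^2/\sqrt6$, which is about $0.408n^2$. In the other direction, a parameter count shows that about $0.211n^2$ summands are needed. As far as we know, the correct constant has not been determined.

\section{How to Close the Gap}

We begin by naming the two quantities under discussion.

\begin{defn}
Let $\nu(n)$ be the least $r$ such that \eqref{gauss} is solvable for every $R\in\K$. Let $\nu_\pm(n)$ be the least $r$ such that every $R\in\K$ has the form $\sum_{\alpha=1}^r\pm h_\alpha\wedge h_\alpha$, where the signs may depend on $R$.
\end{defn}

Our main result is that the parameter count gives the right constant for both.

\begin{thm}\label{intro}
As $n\to\infty$, both $\nu(n)$ and $\nu_\pm(n)$ are equal to
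$$\left(\frac{3-\sqrt3}{6}+o(1)\right)n^2.$$
\end{thm}

The transition is abrupt. With a smaller constant almost no curvature tensor is realized, and with a larger constant all of them are. The solutions can also be chosen smoothly over a whole manifold:

\begin{thm}\label{introglobal}
There are integers $r(n)=\big(\frac{3-\sqrt3}{6}+o(1)\big)n^2$ with the following property. Every smooth Riemannian $n$-manifold carries smooth symmetric $2$-tensors $h_1,\ldots,h_{r(n)}$ which satisfy \eqref{gauss} at each point.
\end{thm}

Two limits on these statements should be noted. They identify the leading term of $\nu(n)$ and not its exact value. They also concern the Gauss equation alone; an isometric immersion must in addition satisfy the Codazzi and Ricci equations.

The proof looks for a flat second fundamental form at which \eqref{gauss} has surjective linearization. We build one from rank one forms that each involve at most two blocks of a decomposition of $E^*$. The obstruction to surjectivity then breaks up over quadruples of blocks. A quadruple can be divided into two pairs in three ways, and each way gives a subspace of a fourfold tensor product. These subspaces have relative dimension $(1-c)^2$, where $c$ is the density of the forms chosen, and we need them to be independent. This is only possible if $3(1-c)^2\leqslant1$. We show that a random choice comes asymptotically close to independence even in the case of equality.

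\section{Chapter Layouts}

Chapter \ref{ch2} contains the algebra. Section \ref{algstandard} collects known facts, including the lower bound. Section \ref{removing} shows that a small failure of surjectivity can be repaired cheaply.

Chapter \ref{ch3} contains the probability. Section \ref{freestandard} lists the results from free probability that we use. Section \ref{variations} computes the limiting moments of our random model, and Section \ref{ranks} turns these into an estimate of ranks.

In Chapter \ref{ch4} we state Theorem \ref{intro} in a more detailed form and prove it. Chapter \ref{ch5} gives the geometric consequences, including Theorem \ref{introglobal}, and closes with a conjecture.

\section{Conventions}

Vector spaces are real unless we say otherwise. For $v,w\in E^*$ we write $vw:=\frac12(v\otimes w+w\otimes v)\in S$ and $v^2:=vv$. The squares $v^2$ span $S$. We put $D:=\dim S=\binom{n+1}{2}$, and throughout we fix
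$$c:=1-\frac1{\sqrt3},\qquad\text{so that}\qquad\frac c2=\frac{3-\sqrt3}{6}\quad\text{and}\quad(1-c)^2=\frac13.$$
The symbol $\tr$ denotes the trace on matrices, normalized so that the identity has trace $1$.

\chapter{Curvature Tensors and Squares of Covectors}\label{ch2}

\section{The Standard Theory}\label{algstandard}

The material in this section is known, and we give the short proofs to fix our notation. The space $\K$ is an irreducible representation of $GL(E)$, of dimension
$$\dim\K=\frac{n^2(n^2-1)}{12}=\binom{D+1}{2}-\binom{n+3}{4}.$$
The products $h\wedge h'$ span a nonzero subrepresentation, so they span $\K$.

\begin{defn}
Let $\beta(n)$ be the least $r\in\{0,\ldots,D\}$ such that $\binom{D-r+1}{2}\leqslant\binom{n+3}{4}$.
\end{defn}

Solving this inequality gives $\beta(n)=D-n^2/\sqrt{12}+O(n)=\frac c2n^2+O(n)$.

\begin{lem}\label{lower}
If $r<\beta(n)$ then the tensors $\sum_{\alpha=1}^r\pm h_\alpha\wedge h_\alpha$ form a semialgebraic subset of $\K$ of positive codimension. In particular $\beta(n)\leqslant\nu_\pm(n)$.
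\end{lem}
\begin{proof}
Such a tensor is the image of $\sum\pm h_\alpha\otimes h_\alpha$ under a fixed linear map, and every symmetric element of $S\otimes S$ of rank at most $r$ has this form. These elements make up an algebraic set of dimension $\binom{D+1}{2}-\binom{D-r+1}{2}$. For $r<\beta(n)$ this is less than $\dim\K$.
\end{proof}

For the upper bound we use the identity $v^2\wedge v^2=0$. The device of linearizing at a flat form goes back to \cite{BBG}.

\begin{defn}
A tuple $(v_1,\ldots,v_r)$ in $E^*$ is \emph{spanning} if $\sum_\alpha v_\alpha^2\wedge S=\K$. Let $\sigma(n)$ be the least length of a spanning tuple.
\end{defn}

\begin{lem}\label{regularzero}
Let $r\geqslant\sigma(n)$ and fix signs $\epsilon_1,\ldots,\epsilon_r$. Then the following map is surjective:
$$\gamma:S^r\to\K,\qquad\gamma(h):=\sum_{\alpha=1}^r\epsilon_\alpha\,h_\alpha\wedge h_\alpha.$$
\end{lem}
\begin{proof}
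Take a spanning tuple of length $r$. At the point $(v_1^2,\ldots,v_r^2)$ the map $\gamma$ vanishes and has surjective derivative. Its image therefore contains a neighbourhood of $0$. The image is also closed under multiplication by positive scalars.
\end{proof}

\begin{rem}\label{monotone}
Restriction to a subspace of $E$ is surjective on curvature tensors and respects $\wedge$. It thus takes spanning tuples to spanning tuples, so $\sigma(n)$ is nondecreasing in $n$.
\end{rem}

It is easier to test the spanning condition in dual form.

\begin{defn}
For a subspace $H\subseteq S$, let $\Rel(H)$ be the space of symmetric bilinear forms $B$ on $S$ such that:
\begin{enumerate}
\item $B(v^2,v^2)=0$ for all $v\in E^*$.
\item $B(h,-)=0$ for all $h\in H$.
\end{enumerate}
We call these forms the \emph{relations} of $H$.
\end{defn}

\begin{lem}\label{dual}
If the span of $v_1^2,\ldots,v_r^2$ has no nonzero relations then $(v_1,\ldots,v_r)$ is spanning.
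\end{lem}
\begin{proof}
Let $\lambda\in\K^*$ annihilate each $v_\alpha^2\wedge S$. Then $B(h,h'):=\lambda(h\wedge h')$ is a relation, so it is zero. The products $h\wedge h'$ span $\K$, so $\lambda=0$.
\end{proof}

\section{Removing the Last Relations}\label{removing}

Our random construction will leave some relations. We now show that the number of extra squares needed to remove them is only of the order of the square root of their dimension. The argument uses strictly decreasing increments, in the spirit of Nenashev's work \cite{Nenashev} on Fr\"oberg's conjecture.

For a vector space $U$ of symmetric bilinear forms on $S$ and for $v\in E^*$, we write
$$Uv^2:=\{B(v^2,-):B\in U\}\subseteq S^*,\qquad U_v:=\{B\in U:B(v^2,-)=0\}.$$
We also set $\rho(U):=\max_v\dim Uv^2$. This is the maximal rank of a matrix depending polynomially on $v$, so it is attained on a dense open subset of $E^*$. As the squares span $S$, we have $\rho(U)\geqslant1$ whenever $U\neq0$.

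\begin{lem}\label{drop}
Let $U\neq0$ and let $v$ satisfy $\dim Uv^2=\rho(U)$. Then
$$\dim U_v=\dim U-\rho(U)\qquad\text{and}\qquad\rho(U_v)<\rho(U).$$
\end{lem}
\begin{proof}
The first claim is rank-nullity. For the second, choose $B_0\in U$ with $B_0(v^2,-)\neq0$. The polynomial $w\mapsto B_0(v^2,w^2)$ is nonzero. We can therefore choose $w$ at which it does not vanish and for which $\dim U_vw^2=\rho(U_v)$.

By symmetry of the forms, every element of $U_vw^2$ vanishes on $v^2$. The element $B_0(w^2,-)$ of $Uw^2$ does not. Hence $U_vw^2$ is a proper subspace of $Uw^2$, and
$$\rho(U_v)<\dim Uw^2\leqslant\rho(U).\qedhere$$
\end{proof}

\begin{prop}\label{repair}
If $H\subseteq S$ is spanned by $r$ squares then $\sigma(n)\leqslant r+\sqrt{2\dim\Rel(H)}$.
\end{prop}
\begin{proof}
Start with $U_0:=\Rel(H)$. As long as $U_j\neq0$, choose $w_{j+1}$ as in Lemma \ref{drop} and set $U_{j+1}:=(U_j)_{w_{j+1}}$. The dimension falls at each step, so there is a first $t$ with $U_t=0$. The numbers $\rho(U_0),\ldots,\rho(U_{t-1})$ are distinct positive integers with sum $\dim U_0$. Thus $t(t+1)/2\leqslant\dim U_0$.

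By construction $U_t$ is the space of relations of $H+\langle w_1^2,\ldots,w_t^2\rangle$. Lemma \ref{dual} now gives a spanning tuple of length $r+t$.
\end{proof}

\chapter{Random Projections}\label{ch3}

\section{The Standard Theory}\label{freestandard}

We record the facts that we need from free probability. Two distinct blocks of a partition of $\{1,\ldots,m\}$ \emph{cross} if there are $a<b<a'<b'$ with $a,a'$ in one block and $b,b'$ in the other. We write $NC(m)$ for the set of partitions with no crossing, and $|\pi|$ for the number of blocks of $\pi$.

Let $\tau$ be a unital linear functional on an algebra and let $w=x_1\cdots x_m$ be a word in given elements. The free cumulants $\kappa$ are defined recursively by
\begin{equation}\label{momcum}
\tau(w)=\sum_{\eta\in NC(m)}\ \prod_{J\in\eta}\kappa(w|_J).
\end{equation}
Here $w|_J$ is the subword in the positions $J$. The first two statements below can be found in Lectures 11 and 12 of \cite{NS}, and the third follows from Example 3.6.7 of \cite{VDN}.

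\begin{prop}\label{freefacts}
\leavevmode
\begin{enumerate}
\item If the letters of a word are taken from freely independent subalgebras, and not all from the same one, then its free cumulant is zero.
\item The free Poisson law $\mu$ of rate $c$ has $m$-th moment $\sum_{\pi\in NC(m)}c^{|\pi|}$. It has an atom of mass $1-c$ at $0$, and the rest of its mass lies in $[(1-\sqrt c)^2,(1+\sqrt c)^2]$.
\item Freely independent projections $p,q$ in a von Neumann algebra with a faithful normal tracial state $\tau$ satisfy $\tau(p\vee q)=\min(1,\tau(p)+\tau(q))$.
\end{enumerate}
\end{prop}

\section{Variations}\label{variations}

The law $\mu$ is the limiting spectral distribution of a sum of projections onto random product vectors, as shown by Ambainis, Harrow and Hastings \cite{AHH}. We need the joint behaviour of six such sums acting on overlapping tensor factors. The limit is a mixture of classical and free independence of the kind studied in \cite{Mlotkowski} and \cite{SW}. Charlesworth and Collins \cite{CC} obtained such mixtures from unitarily invariant matrices on overlapping factors. Our matrices have to be built from product vectors, so we compute their moments directly.

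By an \emph{edge} we mean a two element subset $e$ of $\{1,2,3,4\}$, and we write $\bar e$ for its complement. The six edges fall into three pairs $\{e,\bar e\}$, which we call \emph{colours} and number $1,2,3$. Two distinct edges are disjoint exactly when they have the same colour.

\begin{defn}\label{model}
Let $V:=\R^k$ and $s:=\lfloor ck^2\rfloor$. For each edge $e=\{i,j\}$ and each $\alpha\in\{1,\ldots,s\}$, choose unit vectors $u_{e,\alpha,i}$ and $u_{e,\alpha,j}$ in $V$, all uniformly and independently.
\begin{itemize}
\item Let $p_{e,\alpha}$ be the operator on $V^{\otimes4}$ which projects factor $i$ onto $u_{e,\alpha,i}$, projects factor $j$ onto $u_{e,\alpha,j}$, and is the identity on the other two factors.
\item Set $G_e:=\sum_\alpha p_{e,\alpha}$ and let $P_e$ be the orthogonal projection onto its kernel.
\item If $\{e,\bar e\}$ has colour $l$, set $Q_l:=P_eP_{\bar e}$. This is a projection, since $P_e$ and $P_{\bar e}$ act on different factors.
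\end{itemize}
\end{defn}

We start with a calculation on a single factor.

\begin{lem}\label{oneleg}
Let $\pi$ be a partition of $\{1,\ldots,m\}$. Attach to its blocks independent uniform unit vectors in $\R^k$, let $u_a$ be the vector of the block containing $a$, and set
$$T(\pi):=\Ex\tr\big(u_1u_1^{t}\cdots u_mu_m^{t}\big).$$
If $\pi$ has no crossing then $T(\pi)=k^{-|\pi|}$. Otherwise $T(\pi)=O(k^{-|\pi|-1})$ as $k\to\infty$.
\end{lem}
\begin{proof}
We simplify $\pi$ by two moves. If two cyclically consecutive positions lie in the same block then we delete one of them, which leaves $T$ unchanged. If a block is a singleton then we delete it; this divides $T$ by $k^{-1}$, because $\Ex\,uu^t=k^{-1}I$. Both moves preserve $k^{|\pi|}T(\pi)$, and neither changes whether there is a crossing.

A nonempty partition without crossings has a block which is an interval, so it admits a move. It thus reduces to the empty partition, for which $T=1$.

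If $\pi$ has a crossing then we may assume that no move applies. Then $m\geqslant2|\pi|$, and with indices read modulo $m$ we have
$$T(\pi)=k^{-1}\,\Ex\prod_{a=1}^m\langle u_a,u_{a+1}\rangle.$$
Each factor is the inner product of two independent uniform unit vectors, so it has $L^m$-norm $O(k^{-1/2})$. H\"older's inequality gives $T(\pi)=O(k^{-1-m/2})$, which is enough.
\end{proof}

Let $w=(e_1,\ldots,e_m)$ be a word in the edges. We call a partition of $\{1,\ldots,m\}$ \emph{admissible} for $w$ if $e_a$ is constant on each block and if blocks which cross have disjoint edges.

\begin{lem}\label{moments}
As $k\to\infty$, we have
$$\Ex\tr(G_{e_1}\cdots G_{e_m})\longrightarrow\phi(w):=\sum_{\pi\ \mathrm{admissible}}c^{|\pi|}.$$
\end{lem}
\begin{proof}
Expand the product as a sum over $(\alpha_1,\ldots,\alpha_m)$. Group the terms by the partition $\pi$ in which $a$ and $b$ lie in the same block exactly when $(e_a,\alpha_a)=(e_b,\alpha_b)$. Each $\pi$ on whose blocks the edge is constant arises from $(1+o(1))(ck^2)^{|\pi|}$ terms.

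Let $\pi_i$ consist of those blocks whose edge contains $i$. The trace of each term is a product over the four tensor factors, and these involve independent vectors. Its expectation is therefore $\prod_iT(\pi_i)$. Every block occurs in exactly two of the $\pi_i$, so $\sum_i|\pi_i|=2|\pi|$. By Lemma \ref{oneleg}, the contribution of $\pi$ tends to $c^{|\pi|}$ if no $\pi_i$ has a crossing, and to $0$ otherwise. The first case is admissibility.
\end{proof}

We next identify $\phi$. Let $\M_1,\M_2,\M_3$ be copies of $L^\infty(\mu\otimes\mu)$ and let $(\M,\tau)$ be their tracial free product. If $\{e,\bar e\}$ has colour $l$, let $g_e$ and $g_{\bar e}$ be the two coordinate functions in $\M_l$.

\begin{prop}\label{limit}
For every word $w$ we have $\phi(w)=\tau(g_{e_1}\cdots g_{e_m})$.
\end{prop}
\begin{proof}
First suppose that $w$ only uses the edges $e$ and $\bar e$. An admissible partition is then a noncrossing partition of the positions of $e$ together with one of the positions of $\bar e$. So $\phi(w)$ is a product of two moments of $\mu$, as required.

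For general $w$ we use Lehner's description \cite{Lehner} of free cumulants. Call a partition \emph{connected} if the graph on its blocks, with crossing blocks joined, is connected. Merging the blocks in each component of this graph turns any partition into a noncrossing one. In this way partitions correspond bijectively to noncrossing partitions $\eta$ equipped with a connected partition of each block of $\eta$. Admissibility can be checked on each block of $\eta$ separately. Hence $\phi$ satisfies \eqref{momcum} with
$$\kappa(w)=\sum_{\pi\ \mathrm{admissible\ and\ connected}}c^{|\pi|}.$$

Crossing blocks of an admissible partition have the same colour. It follows that $\kappa(w)=0$ if $w$ uses more than one colour. By Proposition \ref{freefacts} the cumulants of $\tau$ also vanish on such words. On words of a single colour the two families of cumulants agree, since the moments do. All the cumulants therefore agree, and so do all the moments.
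\end{proof}

\section{Passing from Moments to Ranks}\label{ranks}

The projections $P_e$ are not continuous functions of the $G_e$, so their convergence needs an argument. Let $z_e\in\M$ be the projection onto the kernel of $g_e$.

\begin{lem}\label{kernels}
For every word we have $\Ex\tr(P_{e_1}\cdots P_{e_m})\to\tau(z_{e_1}\cdots z_{e_m})$.
\end{lem}
\begin{proof}
Fix an even integer $d\geqslant m$ and write $\|X\|_d:=(\Ex\tr|X|^d)^{1/d}$. Let $0<\varepsilon<1$. The support of $\mu$ is compact and $0$ is an isolated point of it. We can thus choose a real polynomial $f$ with $f(0)=1$ and $|f|\leqslant\varepsilon$ on the rest of the support. Then $\|f(g_e)-z_e\|\leqslant\varepsilon$.

Counting dimensions gives $\tr P_e\geqslant1-s/k^2\geqslant1-c$. Since $f(0)=1$ we also have
$$\|f(G_e)-P_e\|_d^d=\Ex\tr f(G_e)^d-\Ex\tr P_e.$$
By Lemma \ref{moments} the upper limit of this is at most $\int f^d\,d\mu-(1-c)\leqslant\varepsilon^d$.

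Now replace the $P_{e_a}$ by $f(G_{e_a})$ one at a time. By the noncommutative H\"older inequality for the trace $\Ex\tr$, this changes the moment by at most $m2^m\varepsilon+o(1)$. The same bound holds when we replace the $z_{e_a}$ by $f(g_{e_a})$. The moments of the $f(G_e)$ converge to those of the $f(g_e)$, by Lemma \ref{moments} and Proposition \ref{limit}. Letting $\varepsilon\to0$ finishes the proof.
\end{proof}

\begin{defn}\label{defect}
The \emph{defect} $\delta$ of the model is the dimension of the space
$$\{(x_1,x_2,x_3):x_l\in\operatorname{Im}Q_l,\ x_1+x_2+x_3=0\}.$$
We put $\varepsilon_k:=k^{-4}\,\Ex\,\delta$.
\end{defn}

\begin{prop}\label{smalldefect}
We have $\varepsilon_k\to0$ as $k\to\infty$.
\end{prop}
\begin{proof}
Let $Y:=Q_1+Q_2+Q_3$. The image of a sum of positive operators is the sum of their images, so
$$\varepsilon_k=\Ex\tr Y-k^{-4}\,\Ex\rank Y.$$

Set $q_l:=z_ez_{\bar e}\in\M_l$ and $y:=q_1+q_2+q_3$. The $q_l$ are freely independent projections of trace $(1-c)^2=1/3$. Two applications of Proposition \ref{freefacts} give $\tau(q_1\vee q_2\vee q_3)=1$. Thus the law of $y$ has no atom at $0$.

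By Lemma \ref{kernels} the moments of $Y$ converge to those of $y$. In particular $\Ex\tr Y\to1$. All spectra lie in $[0,3]$, so the expected spectral measure of $Y$ converges weakly to the law of $y$. The portmanteau theorem for the open set $(0,\infty)$ now gives $k^{-4}\,\Ex\rank Y\to1$.
\end{proof}

\chapter{Building the Solutions}\label{ch4}

\section{The Theorem}

Here is the detailed form of Theorem \ref{intro}.

\begin{thm}\label{main}
We have
$$\frac c2n^2-O(n)\leqslant\beta(n)\leqslant\nu_\pm(n)\leqslant\nu(n)\leqslant\sigma(n)\leqslant\left(\frac c2+o(1)\right)n^2.$$
Moreover:
\begin{enumerate}
\item If $r<\beta(n)$ then almost no $R\in\K$ has the form $\sum_{\alpha=1}^r\epsilon_\alpha h_\alpha\wedge h_\alpha$ for any choice of signs $\epsilon_\alpha$.
\item If $r\geqslant\sigma(n)$ then every $R\in\K$ has this form for every choice of signs.
\end{enumerate}
\end{thm}

Lemmas \ref{lower} and \ref{regularzero} prove everything here except the upper bound on $\sigma(n)$. We prove that bound in the next two sections.

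\section{Candidate Squares}

Suppose that $n=bk$ and decompose $E^*=V_1\oplus\cdots\oplus V_b$, where each $V_i$ is a copy of the Euclidean space $V=\R^k$. Then
$$S=\bigoplus_iS^2V_i\ \oplus\ \bigoplus_{i<j}V_iV_j,$$
and we identify $V_iV_j$ with $V_i\otimes V_j$.

\begin{defn}\label{candidate}
For each pair $i<j$ choose $s=\lfloor ck^2\rfloor$ pairs of unit vectors $(u,u')\in V_i\times V_j$, all uniformly and independently. Let $H_{ij}\subseteq V_iV_j$ be the span of the products $uu'$. Define
$$H:=\bigoplus_iS^2V_i\ \oplus\ \bigoplus_{i<j}H_{ij}.$$
\end{defn}

\begin{lem}\label{count}
The space $H$ is spanned by $b\binom{k+1}{2}+s\binom b2$ squares.
\end{lem}
\begin{proof}
Each $S^2V_i$ has a basis of squares. Modulo these spaces we have $2uu'\equiv(u+u')^2$.
\end{proof}

For each four element subset $I$ of $\{1,\ldots,b\}$, the vectors attached to the six pairs in $I$ form a copy of the model in Definition \ref{model}. We write $\delta_I$ for its defect.

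\begin{lem}\label{blocks}
We have $\dim\Rel(H)\leqslant b^3k^4+\sum_I\delta_I$.
\end{lem}
\begin{proof}
Let $B\in\Rel(H)$. To simplify the notation take $I=\{1,2,3,4\}$. Consider the three $4$-linear forms on $V_1\times V_2\times V_3\times V_4$ given by
$$B(v_1v_2,v_3v_4),\qquad B(v_1v_3,v_2v_4),\qquad B(v_1v_4,v_2v_3).$$
Using the inner products, we view them as tensors $x_1,x_2,x_3\in V^{\otimes4}$.

The form $B$ annihilates $H_{12}$ and $H_{34}$. Thus $x_1$ lies in $H_{12}^\perp\otimes H_{34}^\perp$, which is the image of the projection $Q_l$ of that colour. The same applies to $x_2$ and $x_3$. Now put $v=t_1v_1+\cdots+t_4v_4$ in the identity $B(v^2,v^2)=0$. The coefficient of $t_1t_2t_3t_4$ is $8$ times the sum of the three forms above. Hence $x_1+x_2+x_3=0$, and the triple lies in a space of dimension $\delta_I$.

Doing this for all $I$ gives a linear map from $\Rel(H)$ to a space of dimension $\sum_I\delta_I$. Any $B\in\Rel(H)$ annihilates every $S^2V_i$. An element of the kernel is therefore determined by its restrictions to $V_iV_j\times V_{i'}V_{j'}$ for pairs $\{i,j\}$ and $\{i',j'\}$ that meet. There are at most $b^3$ such restrictions, and each lies in a space of dimension $k^4$.
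\end{proof}

\section{Completing the Proof}

\begin{proof}[Proof of Theorem \ref{main}]
Each $\delta_I$ has expectation $\varepsilon_kk^4$. So there is a choice of the vectors in Definition \ref{candidate} for which $\sum_I\delta_I\leqslant\varepsilon_kb^4k^4$. Combining Lemmas \ref{count} and \ref{blocks} with Proposition \ref{repair} gives
$$\sigma(bk)\leqslant b\binom{k+1}{2}+ck^2\binom b2+\sqrt{2\,(b^3+\varepsilon_kb^4)\,k^4}.$$

Fix $k$. For arbitrary $n$ take $b=\lceil n/k\rceil$, so that $\sigma(n)\leqslant\sigma(bk)$ by Remark \ref{monotone}. Dividing by $n^2$ and letting $n\to\infty$, we find that
$$\limsup_{n\to\infty}\frac{\sigma(n)}{n^2}\leqslant\frac c2+\sqrt{2\varepsilon_k}.$$
This holds for every $k$, and $\varepsilon_k\to0$ by Proposition \ref{smalldefect}.
\end{proof}

\chapter{Further Geometric Properties}\label{ch5}

\section{Second Order Contact}

The number $\nu(n)$ measures how many extra dimensions are needed to reproduce an arbitrary metric to second order at a point.

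\begin{cor}
Let $p$ be a point of a Riemannian $n$-manifold $(M,g)$ and let $r\geqslant\nu(n)$. Then a neighbourhood of $p$ embeds in $\R^{n+r}$ so that the induced metric has the same $2$-jet as $g$ at $p$. The least $r$ for which this holds for all $M$, $g$ and $p$ is $\nu(n)=(\frac c2+o(1))n^2$.
\end{cor}
\begin{proof}
Identify $T_pM$ isometrically with $\R^n$ and solve \eqref{gauss} there. The graph of the map $x\mapsto\frac12(h_1(x,x),\ldots,h_r(x,x))$ has the same curvature tensor at the origin as $g$ has at $p$. In normal coordinates the $2$-jet of a metric is determined by its curvature, so matching the normal coordinates gives the embedding.

Conversely, any such embedding gives a solution of \eqref{gauss} at $p$, and every element of $\K$ is the curvature at a point of some metric.
\end{proof}

\section{Global Solutions}

To work over a whole manifold we need the tuples that are not spanning to be rare. Let $Z_r$ be the complex affine variety of $r$-tuples in $E^*\otimes\mathbb C$ for which the complexified spanning condition fails. It is cut out by the minors of a real polynomial matrix. Its real points are the real tuples that are not spanning.

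\begin{lem}\label{rare}
If $r\geqslant\sigma(n)$ then $\codim Z_r\geqslant r-\sigma(n)+1$.
\end{lem}
\begin{proof}
This is clear for $r=\sigma(n)$, so it is enough to show that $\codim Z_{r+1}>\codim Z_r$. Let $X$ be an irreducible component of $Z_{r+1}$, and let $\theta_\alpha$ be the projection which omits the $\alpha$-th covector. Then $X\subseteq\theta_\alpha^{-1}(Z_r)$ for each $\alpha$.

Suppose that $\codim X\leqslant\codim Z_r$. Then $X$ is a component of each $\theta_\alpha^{-1}(Z_r)$, so it is invariant under translation in each covector. This makes $X$ the whole space, although a spanning tuple exists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{introglobal}]
Set $r=r(n):=\sigma(n)+n$, which has the stated size by Theorem \ref{main}. Embed the manifold $M$ smoothly in some $\R^N$, and restrict $r$ constant covectors of $\R^N$ to obtain $1$-forms $v_1,\ldots,v_r$. By Lemma \ref{rare}, the choices that fail to be spanning at a given point have codimension at least $n+1$. After stratifying the real points of $Z_r$ and trivializing $T^*M$ locally, the choices that fail somewhere form a countable union of smooth images of manifolds of dimension less than $Nr$. This set has measure zero. We may therefore assume that $(v_\alpha)$ is spanning at every point.

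The bundle map $(h_\alpha)\mapsto2\sum_\alpha v_\alpha^2\wedge h_\alpha$ is now surjective, so it has a smooth linear right inverse $L=(L_\alpha)$. For a smooth function $t>0$ and a field $A$ of curvature tensors, put
$$h_\alpha:=t^{-1}v_\alpha^2+tL_\alpha(A),\qquad\Psi(A):=\sum_\alpha L_\alpha(A)\wedge L_\alpha(A).$$
Then $\sum_\alpha h_\alpha\wedge h_\alpha=A+t^2\Psi(A)$, so we have to solve $A=R-t^2\Psi(A)$.

As $\Psi$ is quadratic, there is a continuous function $C$ on $M$ such that in each fibre
$$|\Psi(A)-\Psi(A')|\leqslant C\,(|A|+|A'|)\,|A-A'|.$$
Put $a:=|R|+1$ and choose $t$ with $t^2Ca\leqslant1/8$. In each fibre the map $A\mapsto R-t^2\Psi(A)$ sends the ball of radius $2a$ into the ball of radius $3a/2$, with Lipschitz constant at most $1/2$. It has a unique fixed point in that ball. By the implicit function theorem this fixed point depends smoothly on the point of $M$.
\end{proof}

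\section{The Error Term - Conjecture}

Our argument gives no explicit rate in Theorem \ref{main}. We expect the parameter count to be accurate to a much smaller error.

\begin{conjecture}
We have $\nu(n)=\beta(n)+O(n)$.
\end{conjecture}

There is some evidence for this from commutative algebra. Let $W$ be the space of quadrics through $r$ general points $[v_\alpha]$ of the projective space of $E^*$, and let $H$ be the span of the $v_\alpha^2$. Then $\Rel(H)$ is the kernel of the multiplication map from $S^2W$ to the quartics that are singular at these points. A conjecture of Iarrobino and Kanev \cite{IK} predicts that this map has maximal rank, apart from a few small cases. It would then be injective as soon as
$$\binom{D-r+1}{2}\leqslant\binom{n+3}{4}-nr,$$
and this holds for some $r=\beta(n)+O(n)$. The proof of Theorem \ref{main} establishes injectivity for some $r=\beta(n)+o(n^2)$.

\begin{thebibliography}{99}

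\bibitem{Agaoka} Y. Agaoka. On the curvature of Riemannian submanifolds of codimension 2. \emph{Hokkaido Math. J.} 14 (1985), 107--135.

\bibitem{AHH} A. Ambainis, A. W. Harrow and M. B. Hastings. Random tensor theory: extending random matrix theory to mixtures of random product states. \emph{Comm. Math. Phys.} 310 (2012), 25--74.

\bibitem{Barvinok} A. I. Barvinok. Problems of distance geometry and convex properties of quadratic maps. \emph{Discrete Comput. Geom.} 13 (1995), 189--202.

\bibitem{BBG} E. Berger, R. Bryant and P. Griffiths. The Gauss equations and rigidity of isometric embeddings. \emph{Duke Math. J.} 50 (1983), 803--892.

\bibitem{CC} I. Charlesworth and B. Collins. Matrix models for $\varepsilon$-free independence. \emph{Arch. Math.} 116 (2021), 585--600.

\bibitem{DFGG} J. C. D\'iaz-Ramos, B. Fiedler, E. Garc\'ia-R\'io and P. Gilkey. The structure of algebraic covariant derivative curvature tensors. \emph{Int. J. Geom. Methods Mod. Phys.} 1 (2004), 711--720.

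\bibitem{DG} J. C. D\'iaz-Ramos and E. Garc\'ia-R\'io. A note on the structure of algebraic curvature tensors. \emph{Linear Algebra Appl.} 382 (2004), 271--277.

\bibitem{Fiedler} B. Fiedler. Determination of the structure of algebraic curvature tensors by means of Young symmetrizers. \emph{S\'em. Lothar. Combin.} 48, Article B48d.

\bibitem{Gilkey} P. B. Gilkey. \emph{Geometric Properties of Natural Operators Defined by the Riemann Curvature Tensor}. World Scientific, 2001.

\bibitem{IK} A. Iarrobino and V. Kanev. \emph{Power Sums, Gorenstein Algebras, and Determinantal Loci}. Lecture Notes in Mathematics 1721, Springer, 1999.

\bibitem{Lehner} F. Lehner. Free cumulants and enumeration of connected partitions. \emph{European J. Combin.} 23 (2002), 1025--1031.

\bibitem{Mlotkowski} W. M{\l}otkowski. $\Lambda$-free probability. \emph{Infin. Dimens. Anal. Quantum Probab. Relat. Top.} 7 (2004), 27--41.

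\bibitem{Nenashev} G. Nenashev. A note on Fr\"oberg's conjecture for forms of equal degrees. \emph{C. R. Math. Acad. Sci. Paris} 355 (2017), 272--276.

\bibitem{NS} A. Nica and R. Speicher. \emph{Lectures on the Combinatorics of Free Probability}. London Mathematical Society Lecture Note Series 335, Cambridge University Press, 2006.

\bibitem{Pataki} G. Pataki. On the rank of extreme matrices in semidefinite programs and the multiplicity of optimal eigenvalues. \emph{Math. Oper. Res.} 23 (1998), 339--358.

\bibitem{SW} R. Speicher and J. Wysocza\'nski. Mixtures of classical and free independence. \emph{Arch. Math.} 107 (2016), 445--453.

\bibitem{VDN} D. V. Voiculescu, K. J. Dykema and A. Nica. \emph{Free Random Variables}. CRM Monograph Series 1, American Mathematical Society, 1992.

\end{thebibliography}

\end{document}
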